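\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand*{\pr}{\mathbb P}
\newcommand*{\ex}{\mathbb E}
\newcommand*{\HH}{\mathbb H}
\newcommand*{\barH}{\overline\HH}
\newcommand*{\cF}{\mathcal F}
\newcommand*{\ii}{\mathrm i}
\newcommand*{\eps}{\varepsilon}

\title{The exact range of almost sure continuity of SLE in $(t,\kappa)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the Loewner chains driven by $\sqrt\kappa B$, with the same Brownian motion $B$ for all $\kappa$. Friz, Tran, and Yuan showed that their traces almost surely exist and are jointly continuous in $(t,\kappa)$ for $\kappa<8/3$. We prove that this holds on $[0,4]\cup[32/3,\infty[$, endpoints included, and that this range is optimal. Almost surely, there is a dense set of $\kappa\in{]4,32/3[}$ for which the chain is not generated by a curve. Both results come from measuring the sensitivity to $\kappa$ along each trajectory of the forward Loewner flow.
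\end{abstract}

\tableofcontents

\section{Introduction}

Chordal SLE$_\kappa$ is the Loewner chain driven by $\sqrt\kappa B$, where $B$ is a standard Brownian motion. For each fixed $\kappa\ge0$ it is almost surely generated by a curve $\gamma(\cdot,\kappa)$, called the trace \cite{RS05,LSW04}. The exceptional null set depends on $\kappa$. So it is not clear whether one sample of $B$ produces a trace for all $\kappa$, nor whether these traces depend continuously on $\kappa$.

Johansson Viklund, Rohde, and Wong \cite{JVRW14} proved both properties for $\kappa<8(2-\sqrt3)\approx2.1$, and remarked that their proof also works for $\kappa>8(2+\sqrt3)\approx29.9$. Friz, Tran, and Yuan \cite{FTY21} enlarged the first range to $\kappa<8/3$; see also \cite{BLM21}. To our knowledge, these are the best ranges obtained so far. In this paper we find the exact range. All traces are parametrised by half-plane capacity.

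\begin{theorem}\label{thm:main}
Let $\mathcal K=[0,4]\cup[32/3,\infty[$. Almost surely, the chain driven by $\sqrt\kappa B$ is generated by a curve $\gamma(\cdot,\kappa)$ for every $\kappa\in\mathcal K$, and $\gamma$ is continuous on $[0,\infty[\times\mathcal K$. It is locally H\"older continuous in $(t,\kappa)$ away from $\kappa\in\{0,4,32/3\}$.
\end{theorem}

\begin{theorem}\label{thm:main2}
Almost surely, for every $T>0$, the set of $\kappa$ for which the chain driven by $\sqrt\kappa B$ is not generated by a curve on $[0,T]$ is dense in $]4,32/3[$.
\end{theorem}

\begin{corollary}\label{cor:main}
For a non-trivial interval $I\subseteq[0,\infty[$, the following are equivalent:\\
(i) almost surely, the trace exists for all $\kappa\in I$;\\
(ii) the field $\gamma$ has a continuous modification on $[0,1]\times I$;\\
(iii) $I\subseteq\mathcal K$.
\end{corollary}

In particular, the extension to all $\kappa$ asked about in \cite[Section 1]{FTY21} is false, even if $\kappa=8$ is left out. Weaker forms of continuity do hold in the gap. The trace is continuous in law for $\kappa<8$ \cite[Theorem 1.10]{KS17}, and in probability for $\kappa\ne8$ \cite[Theorem 1.2]{FTY21}. (The quasi-sure statements of \cite{Mar20} refer to a family of laws, one for each $\kappa$, which is again a different notion.) On $[0,4]$, almost sure continuity of the welding homeomorphism was proved in \cite{BMS20}.

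Let us explain informally where the two thresholds come from. Follow a point $z$ under the centred forward flow $Z_t$, and let $\phi=\log(|Z|/\operatorname{Im}Z)$. This quantity is large when $z$ lies behind a narrow bottleneck, and it drops when the curve enters the bottleneck. A drop of size $D$ amplifies a change of $\kappa$ by a factor $e^D$. Varying $\kappa$ therefore gives about $e^D$ different trials. For $\kappa<8$, such a drop has probability $e^{-(8/\kappa-1)D}$, and this gives the threshold $4$.

For $\kappa>8$ drops are typical, but a rise of size $D$ has probability $e^{-\theta D}$, where $\theta=1-8/\kappa$. Each rise has to be paid for with the trials created by \emph{earlier} drops. Successive oscillations of sizes $D_1<D_2<\cdots$ are thus possible when
\[ \theta(D_1+\dots+D_k)\le D_{k-1}+\text{const}. \]
This has the unbounded solution $D_k=2^k$ if $\theta<1/4$, and it has none if $\theta>1/4$. The value $\theta=1/4$ corresponds to $\kappa=32/3$. (A recursion of the same type underlies the doubling strategy in linear search \cite{BN70}.)

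Several of our tools come from earlier work. Proving regularity by running the forward flow from a grid of points is the approach of Yuan \cite{Yua21}. The time change and the diffusion $J$ below are the forward versions of those of Lawler \cite{Law09}, which are also used in \cite{FTY21}. Two flows are compared through a linear equation, as in \cite[Lemma 2.3]{JVRW14}. There are two main new steps. One is a union bound in which the mesh of the $\kappa$-grid depends on the past of the trajectory (Proposition~\ref{pr:uniform}). The other is a matching construction of exceptional parameters (Section~\ref{sec:exceptional}). At these parameters the chain behaves much like the deterministic spirals of \cite{LMR10}. The endpoints $4$ and $32/3$ need separate arguments, which use the monotonicity of real Bessel flows.

\section{Estimates for the Loewner flow that are uniform in $\kappa$}

\subsection{Notation}

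We use the parameter $a=2/\kappa$, so $\kappa=4,\,8,\,32/3$ correspond to $a=1/2,\,1/4,\,3/16$. For $z\in\barH\setminus\{0\}$, let $Z_t=Z^a_t(z)$ solve
\[ Z_t=z+\int_0^t\frac a{Z_s}\,ds-B_t \]
up to its lifetime, when it reaches $0$. Solutions may also be started at later times. We call non-real solutions \emph{trajectories} and write $Z=X+\ii Y$. Real solutions are denoted by $R$. Up to sign they are Bessel processes of dimension $1+2a$, killed at $0$. Positive solutions are increasing in both $a$ and the starting point. We write $(\cF_t)$ for the filtration of $B$.

Let $g_t(z)=Z_t(z)+B_t$, $f_t=g_t^{-1}$, and $\hat f_t=f_t(\cdot+B_t)$. If $\gamma^a(t)=\lim_{y\searrow0}\hat f^a_t(\ii y)$ exists and is continuous in $t$, then $\gamma^a$ generates the chain and each $\hat f_t$ extends continuously to $\barH$ \cite[Theorem 4.1]{RS05}. In the notation of the introduction, $\gamma(t,\kappa)=\sqrt\kappa\,\gamma^{2/\kappa}(t)$. The equation implies
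\begin{equation}\label{eq:apriori}
|X_s|\le2\sup_{[0,t]}|B|,\qquad Y_s^2\le y^2+2at\qquad\text{for }s\le t,\text{ if }Z_t=\ii y .
\end{equation}

For any solution, $g_t'(z)=\exp(-a\int_0^tZ_s^{-2}ds)$. We set
\[ u_t=\int_0^t\frac{ds}{|Z_s|^2},\qquad Q_t=\frac{|Z_t|}{|g_t'(z)|}, \]
and call $u$ the \emph{clock} of the solution. Subscripts refer to real time, and arguments in brackets to clock time. For a trajectory, define
\[ \sinh J=\frac XY,\qquad \phi=\log\cosh J=\log\frac{|Z|}Y\ge0,\qquad \Lambda_t=\int_0^te^{-2\phi_s}\,du_s . \]
Then
\begin{equation}\label{eq:identities}
Y_t=Y_0e^{-au_t},\qquad \Upsilon_t:=\frac{Y_t}{|g_t'(z)|}=Y_0e^{-2a\Lambda_t},\qquad Q_t=\Upsilon_te^{\phi_t}.
\end{equation}
If $Z_t=\ii y$, then $\Upsilon_t=y|\hat f_t'(\ii y)|$.

Fix $(a,z)$ and let $\nu=2a-\frac12$. By It\^o's formula, there is a Brownian motion $W$ in clock time with
\begin{equation}\label{eq:J}
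dJ=\nu\tanh J\,du+dW,\qquad d\phi=\nu\,du+(\tfrac12-\nu)\,d\Lambda+\tanh J\,dW .
\end{equation}
Since $|\tanh|\le1$, for every bounded predictable $h$ the process
\begin{equation}\label{eq:supermart}
\mathcal M^h=\exp\Big(\int h\,d\phi-\int(\nu h+\tfrac12h^2)\,du-(\tfrac12-\nu)\int h\,d\Lambda\Big)
\end{equation}
is a supermartingale. Hence $\pr(\sup\log\mathcal M^h\ge x)\le e^{-x}$.

For a positive real solution, the role of $\phi$ is played by
\[ \psi=\log(Q/Q_0)=\log(R/R_0)+au . \]
In clock time, $\psi$ is a Brownian motion with drift $\nu$.

\subsection{Two deterministic lemmas}

\begin{lemma}\label{le:perturb}
Let $Z,\tilde Z$ be solutions with parameters $a,\tilde a\le A$ and starting points $z,\tilde z$. Suppose that $Z$ is alive at time $t$, and set
\[ \eta_s=\frac1{Q_s}\Big(|\tilde z-z|+|\tilde a-a|\int_0^sQ_r\,du_r\Big),\qquad \beta=\sup_{s\le t}\eta_s+\int_0^t(\eta_s+|\tilde a-a|)\,du_s . \]
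There is $c(A)>0$ such that if $\beta\le c(A)$, then $\tilde Z$ is alive at time $t$, and on $[0,t]$
\[ |\tilde Z-Z|\le4\eta|Z|,\qquad \tilde u=u+O(\beta). \]
If moreover $\tilde z\in\HH$, then
\[ \tilde\phi=\begin{cases}\phi+\log(Y_0/\tilde Y_0)+O(\beta)&\text{if }z\in\HH,\\ \psi+\log(z/\tilde Y_0)+O(\beta)&\text{if }z>0.\end{cases} \]
The implied constants depend only on $A$.
\end{lemma}

\begin{proof}
The difference $\Delta=\tilde Z-Z$ satisfies
\begin{equation}\label{eq:diff}
\dot\Delta=\frac{\tilde a-a}{\tilde Z}-\frac{a\Delta}{Z\tilde Z}.
\end{equation}
Let $\omega=|\Delta/Z|$, and stop when $\omega=1/2$ or $2A\int\omega\,du=\log2$. Until then $|(Z\tilde Z)^{-1}-Z^{-2}|\le2\omega|Z|^{-2}$. So the propagator of \eqref{eq:diff} from time $r$ to time $s$ has modulus at most $2|g_s'(z)/g_r'(z)|$. This gives
\[ |\Delta_s|\le2|g_s'(z)|\Big(|\Delta_0|+2|\tilde a-a|\int_0^sQ_r\,du_r\Big), \]
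that is, $\omega\le4\eta$. For small $\beta$ we therefore do not stop by time $t$. Next, $d\tilde u=(1+O(\eta))\,du$, so $\tilde u=u+O(\beta)$ and $\tilde a\tilde u=au+O(\beta)$. The last claim follows from $e^{\tilde\phi}=|\tilde Z|e^{\tilde a\tilde u}/\tilde Y_0$.
\end{proof}

The next lemma has an obvious mirror image for $X\le-Y$.

\begin{lemma}\label{le:compare}
Let $Z$ be a trajectory with parameter $a$ such that $X\ge Y$ on $[p,q]$ and $Y_p\le y$. Let $R$ be a real solution with parameter $b$ and $R_p>0$. Then, for $t\in[p,q]$ and as long as $R$ is alive,
\[ R_t\le X_t+y+(R_p-X_p)^++(b-a)^+(t-p)/y . \]
If $b\ge a$ and $R_p\ge X_p$, then $R\ge X$ on $[p,q]$.
\end{lemma}

\begin{proof}
The drift $aX/(X^2+Y^2)$ of $X$ lies between $a/(X+y)$ and $a/X$. So the derivative of $R-X$ is at most $(b-a)^+/y$ when $R\ge X+y$. It is non-negative when $R\le X$ and $b\ge a$.
\end{proof}

\subsection{A union bound with adaptive mesh}

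Fix a compact interval $I$ of parameters. For an integer $N\ge1$, call $(a,z,t)$ \emph{$N$-admissible} if $a\in I$, $z\in\HH$, $|z|\le e^N$, the trajectory is alive at time $t$, and $\Upsilon_t\ge e^{-N}$. Then $(a,z,s)$ is $N$-admissible for all $s\le t$. We denote the largest drop of $\phi$, and its largest total rise in $K$ steps, by
\[ D_t=\max_{r\le s\le t}(\phi_r-\phi_s),\qquad V^K_t=\max_{0=t_0\le\dots\le t_K=t}\ \sum_{i=1}^K(\phi_{t_i}-\phi_{t_{i-1}})^+ . \]

\begin{proposition}\label{pr:uniform}
For every $K$, almost surely, the following hold for all large $N$ and all $N$-admissible triples.
\begin{enumerate}
\item[(i)] If $I\subset{]1/2,\infty[}$ and $X_t=0$, then $u_t\le CN$.
\item[(ii)] If $I\subset{]0,1/4[}$ and $0<\theta<\theta_0:=1-4\max I$, then
\[ u_t\le C(D_t+N)\qquad\text{and}\qquad\theta V^K_t\le D_t+CN . \]
\end{enumerate}
The constant $C$ is deterministic. It depends on $I$ and $\theta$, but not on $K$.
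\end{proposition}

\begin{proof}
Take an $N$-admissible triple, and let $U=\lceil u_t\rceil\vee1$ and $d=\lceil D_t\rceil$. By \eqref{eq:identities} we have $\phi_0\le2N$ and $\Lambda_t\le N/a$. Moreover $Q_s\ge e^{-N}$ and $Q_r/Q_s\le e^{2N+d}$ for $r\le s\le t$. In Lemma~\ref{le:perturb} we thus have
\[ \eta_s\le e^N|\tilde z-z|+Ue^{2N+d}|\tilde a-a| . \]
Approximate $z$ on a grid of mesh $ce^{-N}/U$, and $a$ on a grid in $I$ of mesh $ce^{-2N-d}/U^2$, with $c$ small. For given $(N,U,d)$ there are at most
\begin{equation}\label{eq:gridsize}
CU^4e^{6N+d}
\end{equation}
grid points $(\tilde a,\tilde z)$, and one of them satisfies
\[ |\tilde\phi-\phi|\le1,\quad|\tilde u-u|\le1\quad\text{on }[0,t],\qquad\tilde\phi_0\le3N,\qquad\tilde\Lambda_t\le CN . \]
We show that if an assertion fails, then a supermartingale \eqref{eq:supermart} of this grid point is large at time $t$. The resulting probabilities will be summable in $N$, and the Borel--Cantelli lemma finishes the proof. Below, $\nu=2\tilde a-\frac12$.

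(i) Fix $\lambda$ with $\frac12<\lambda<2\min I-\frac12$. The process $\tilde\phi$ visits $[d-2,\infty[$ by time $t$, and $\tilde\phi_t\le1$. Take $h=\lambda-\nu$ until the first such visit and $h=-\lambda-\nu$ afterwards. Then
\[ \log\mathcal M^h_t\ge2\lambda d+\tfrac12(\nu^2-\lambda^2)U-CN . \]
By \eqref{eq:gridsize}, the probability that some admissible triple has $X_t=0$ and $U\ge C_0N$ is at most
\[ \sum_{d\ge0}\ \sum_{U\ge C_0N}U^4e^{CN-(2\lambda-1)d-cU}. \]
This is at most $e^{-N}$ if $C_0$ is large.

(ii) Now $\nu<0$. The choice $h=-\nu$ gives $\log\mathcal M^h_t\ge\nu^2U/2-CN$. Summing as before, we exclude $U\ge C_0(d+N)$. This proves the first inequality, and we assume $U<C_0(d+N)$ from now on.

Let $v=\lceil V^K_t\rceil$, take an optimal partition, and let $m_i=\lfloor\phi_{t_i}\rfloor$. All $m_i$ lie in $[0,2N+v]$. By time $t$, the process $\tilde\phi$ makes successive upcrossings of those intervals $[m_{i-1}+2,m_i-1]$ that have positive length. These lengths add up to at least $v-1-4K$. Given $(m_i)$, define the upcrossings by successive hitting times. Take $h=-2\nu\ge\theta_0$ during them and $h=0$ otherwise. Then $\nu h+h^2/2=0$, so
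\[ \log\mathcal M^h_t\ge\theta_0(v-1-4K)-CN . \]
If $\theta V^K_t>D_t+C_1N$, then $d\le\theta v+1-C_1N$. We sum over $v$, $d$, $U$, $(m_i)$, and the grid. The total probability is at most
\[ C_K\sum_{v\ge0}(v+N)^{K+7}e^{-(\theta_0-\theta)v+(C-C_1)N}, \]
where $C$ does not depend on $K$. For $C_1=C+1$ this is summable in $N$.
\end{proof}

\section{Existence and continuity of the traces}

In this section we prove Theorem~\ref{thm:main}. Existence and continuity for $\kappa\in[0,2]$ are contained in \cite[Theorem 1.1]{JVRW14} and Brownian scaling; we need this only near $\kappa=0$. The rest follows from Theorems~\ref{thm:hoelder} and~\ref{thm:endpoints}. We fix a time horizon $T$.

\subsection{H\"older continuity for $0<\kappa<4$ and $\kappa>32/3$}

\begin{theorem}\label{thm:hoelder}
Let $I$ be a compact subinterval of $]1/2,\infty[$ or of $]0,3/16[$. There exist $\alpha>0$ and an almost surely finite random variable $C$ such that
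\begin{equation}\label{eq:derivative}
y|(\hat f^a_t)'(\ii y)|\le Cy^\alpha\qquad\text{for all }a\in I,\ t\le T,\ y\le1 .
\end{equation}
Almost surely, $\gamma^a$ exists for all $a\in I$, and $(t,a)\mapsto\gamma^a(t)$ is H\"older continuous on $[0,T]\times I$.
\end{theorem}

\begin{proof}
\textbf{Part 1.} We show that $u_t\le C_0N$ for all large $N$ and all $N$-admissible triples with $X_t=0$, where $C_0$ is deterministic. For $I\subset{]1/2,\infty[}$ this is Proposition~\ref{pr:uniform}(i). For $I\subset{]0,3/16[}$ it suffices, by part (ii), to bound $D_t$ by a constant multiple of $N$.

Here $\theta_0>1/4$. Fix $1/4<\theta_1<\theta<\theta_0$ and an integer $m>1/(2\sqrt{\theta_1}-1)$. Let $s_{-1}=t$. For $j=0,\dots,m$ choose $s_j\le t_j\le s_{j-1}$ with
\[ \phi_{s_j}-\phi_{t_j}=D_{s_{j-1}}=:d_j . \]
Let $\Sigma_j=d_j+\dots+d_m$ and $\Sigma_{m+1}=0$. Along the partition $0\le s_m\le t_m\le\dots\le t_{j+1}\le s_j$, the total fall of $\phi$ is at least $\Sigma_{j+1}$. Its net change is $\phi_{s_j}-\phi_0\ge d_j-2N$. Hence $V^{2m+1}_{s_j}\ge\Sigma_j-2N$. Proposition~\ref{pr:uniform}(ii), applied at time $s_j$, gives
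\[ \theta\Sigma_j\le d_{j+1}+C_1N=\Sigma_{j+1}-\Sigma_{j+2}+C_1N,\qquad j<m . \]
Let $r_j=\Sigma_{j+1}/\Sigma_j\in[0,1]$. Whenever $(\theta-\theta_1)\Sigma_j>C_1N$, we get $r_j(1-r_{j+1})\ge\theta_1$. This implies
\[ r_j>\tfrac14\qquad\text{and}\qquad r_{j+1}\le1-\theta_1/r_j\le r_j-(2\sqrt{\theta_1}-1). \]
By the choice of $m$, this cannot happen for all $j<m$. For the first $j$ at which it fails,
\[ D_t\le\Sigma_0\le4^j\Sigma_j\le4^mC_1N/(\theta-\theta_1). \]

\textbf{Part 2.} The points $z=\hat f^a_t(\ii y)$ form a bounded set, by \eqref{eq:apriori}. So for large $N$, the inequality $y|(\hat f^a_t)'(\ii y)|\ge e^{-N}$ makes $(a,z,t)$ $N$-admissible. In that case $y=Y_0e^{-au_t}\ge e^{-(1+aC_0)N}$. This proves \eqref{eq:derivative}. Consequently $\hat f^a_t(\ii y)$ converges as $y\searrow0$, uniformly in $(t,a)$ and with error $O(y^\alpha)$. In particular all the traces exist.

For $\operatorname{Im}w\ge y$, the Schwarz lemma gives $|f_t'(w)|\le C/y$. Therefore both
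\[ \partial_tf_t(w)=-\frac{af_t'(w)}{w-B_t}\qquad\text{and}\qquad\partial_af_t(w)=-\int_0^t\frac{ds}{Z_s(z)g_s'(z)},\quad z=f_t(w), \]
are $O(y^{-2})$. Since $B$ is $\frac13$-H\"older,
\[ |\gamma^a(t)-\gamma^b(s)|\le Cy^\alpha+Cy^{-2}\big(|t-s|^{1/3}+|a-b|\big). \]
Optimising over $y$ gives H\"older continuity.
\end{proof}

\subsection{The endpoints $\kappa=4$ and $\kappa=32/3$}

The traces at these two values exist by \cite{RS05}, so only continuity is in question. We obtain it by studying what a trajectory can do once $Y$ is very small. For $\kappa\le4$, it cannot reach the imaginary axis much later.

\begin{lemma}\label{le:four}
Almost surely, for every $\eps>0$ there is $y_0>0$ with the following property. If a trajectory with parameter $a\ge1/2$ satisfies $Y_s\le y_0$ and $X_t=0$ for some $s\le t\le T$, then $t-s\le\eps$.
\end{lemma}

\begin{proof}
Let $\ell=2^j$. Call $r\in[0,T]$ \emph{$j$-bad} if one of the real solutions with parameter $1/2$, started at time $r$ from $\pm1/\ell$, reaches modulus $2e^{-\ell}$ by time $T$. These are two-dimensional Bessel processes. They reach $2e^{-\ell}$ before $\ell$ with probability $O(\ell^{-1}\log\ell)$, and they reach $\ell$ by time $T$ with probability $O(\ell^{-2})$. By Fubini's theorem and Borel--Cantelli, the $j$-bad times have Lebesgue measure at most $2^{-j/2}$ for all large $j$.

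Let $I_j=\{r\in[s,t]:e^{-2\ell}<Y_r\le e^{-\ell}\}$. On $I_j$ the clock advances by at most $2\ell$. So the times in $I_j$ with $|Z_r|\le2/\ell$ have measure at most $8/\ell$. At any other $r\in I_j$ we have $|X_r|\ge1/\ell$. Apply Lemma~\ref{le:compare} with $b=1/2$ and $y=e^{-\ell}$, from time $r$ until the next time at which $|X|=Y$. It shows that $r$ is $j$-bad. Thus $|I_j|\le8\cdot2^{-j}+2^{-j/2}$. If $Y_s\le\exp(-2^{j_0})$, then the $I_j$ with $j\ge j_0$ cover $[s,t]$, and the claim follows.
\end{proof}

For $\kappa\ge32/3$ the trajectory can return later, but essentially only a bounded number of times. Given a trajectory on $[0,t]$, an \emph{excursion} is a connected component of $\{s:|X_s|>Y_s\}$. Its \emph{height} is the supremum of $|X|$ on it. Let $\rho_j=\exp(-2^j)$.

\begin{lemma}\label{le:excursions}
There is a deterministic $m$ such that, almost surely, the following holds for all large $j$. For every trajectory with $a\in[1/8,3/16]$ and $Z_t=\ii y$, where $t\le T$ and $y\le1$, the set $\{s\le t:Y_s\le\rho_{j+2}\}$ is covered by at most $m$ excursions and a set of measure at most $\rho_{j+1}$.
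\end{lemma}

\begin{proof}
\textbf{Step 1.} We record two facts. They hold almost surely for all large $l$, simultaneously for all trajectories in the statement.

(a) \emph{An excursion of height at most $\rho_l$ lasts at most $\rho_l^{1.98}$.} Indeed, while $0<X\le\rho_l$ the drift of $X$ is positive, so $B$ cannot decrease by more than $\rho_l$. It does so with a fixed positive probability in each time block of length $\rho_l^2$. A union bound and Borel--Cantelli give the claim. The case $X<0$ is symmetric.

(b) Call an excursion \emph{$l$-high} if it contains a time at which $\rho_{l+1}<Y\le\rho_l$ and $|X|\ge\rho_{l-1}$. \emph{At most $n_0$ excursions are $l$-high, where $n_0$ is deterministic.} To see this, let $N=2^{l+3}$. We have $\Upsilon\ge Y^2/Y_0$, since $\Lambda\le u$. By \eqref{eq:apriori}, as long as $Y\ge\rho_{l+1}$ the trajectory is $N$-admissible and $\phi\le N$. Proposition~\ref{pr:uniform}(ii) gives $V^K\le C2^l$ up to that time, with $C$ independent of $K$. In each $l$-high excursion not containing time $0$, $\phi$ rises by at least $2^{l-1}-1$. Taking $n_0$ large and $K=2n_0+1$ proves (b).

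\textbf{Step 2.} Next we prove a statement about real solutions. Let $n=\max(40,n_0+1)$, and write
\[ \rho=\rho_{j+1},\qquad\delta=\rho^{1.95},\qquad r=\rho^{0.95}. \]
Let $b$ belong to a grid of mesh at most $\rho^2$ in $[1/8,3/16]$ that contains both endpoints. For $p\le p'$ in $\delta\mathbb Z\cap[0,T+1]$, consider the two real solutions with parameter $b$ started at time $p$ from $\pm r$. Write $p\to p'$ if one of them is alive with $|R_q|\le3r$ at some time $q\ge p$ in $[p'-2\delta,p']$. Call the arrow \emph{long} if, in addition, $|R|$ has reached $\sqrt\rho$ before $q$. These events depend only on the increments of $B$ in $[p,p']$.

Whenever $|R|\le3r$, the solution dies within time $r^2$ with probability bounded below. So, for given $p$, the expected number of arrows $p\to p'$ is at most $Cr^2/\delta=C\rho^{-1/20}$. For long arrows we gain the factor $(r/\sqrt\rho)^{1-2b}\le\rho^{1/4}$, which is the probability of reaching $\sqrt\rho$.

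Consider paths of at most $2n$ arrows, of which more than $n$ are long. By independence, their expected number, summed over $b$ and the initial time, is at most
\[ C\rho^{-4}\rho^{-n/10}\rho^{n/4}\le C\rho^2 . \]
Almost surely, for large $j$ there is no such path.

\textbf{Step 3.} Fix a trajectory, and let $\tau_j$ be the first time at which $Y\le\rho_{j+2}$. Let $\mathcal N_j$ be the number of excursions contained in $]\tau_j,t]$ that have height at least $\rho_j$. We show that $\mathcal N_j\le n$ for all $j\ge j_0$, where $j_0$ is random but does not depend on the trajectory. This is trivial when $\rho_{j+2}<y$. So we may use downward induction, and assume $\mathcal N_i\le n$ for all $i>j$.

Consider the excursions contained in $]\tau_j,t]$. Call one \emph{high} if it is $l$-high for some $l\ge j+2$. For $i>j$, at most $n+1+n_0(i-j)$ high excursions have height at least $\rho_i$. Indeed, at most $n$ of them come after $\tau_i$, at most one contains $\tau_i$, and (b) counts the others.

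Call the excursions of height at least $\rho=\rho_{j+1}$ \emph{links}. They are high, so there are at most $2n$ links. Take a time in $[\tau_j,t]$ that lies neither in a link nor in the excursion containing $\tau_j$, and define $l$ by $\rho_{l+1}<Y\le\rho_l$. Either $|Z|\le2\rho_{l-1}$, or the time lies in a high excursion of height less than $\rho$. The clock advances by at most $C2^l$ for each value of $l$. By (a), these times therefore have measure at most
\begin{equation}\label{eq:gaps}
\sum_{l\ge j+2}C2^l\rho_{l-1}^2+\sum_{i\ge j+1}\big(n+1+n_0(i+1-j)\big)\rho_i^{1.98}\le\delta .
\end{equation}

Round the starting times of the links up to $\delta\mathbb Z$, and call the results $p_1\le p_2\le\cdots$. Append the end of the last link, also rounded up. Choose $b\in[a,a+\rho^2]$ in the grid. We claim that $p_k\to p_{k+1}$ for each $k$.

By \eqref{eq:gaps}, consecutive links are at most $\delta$ apart. If the $k$th link ends before $p_k$, the claim holds with $q=p_k$. Otherwise let $q$ be its end, so that $p_{k+1}\in[q,q+2\delta]$. A link starts with $|X|\le\rho^2$, and the drift of $X$ has modulus at most $a/|X|$. By the modulus of continuity of $B$, we have $|X|\le r$ on the link up to time $p_k$. Lemma~\ref{le:compare} with $y=\rho$ now gives
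\[ |X|\le|R|\le|X|+r+(T+1)\rho\qquad\text{on }[p_k,q]. \]
Thus $|R_q|\le3r$, as claimed. The arrow is long if the link has height at least $\rho_j=\sqrt\rho$. By Step~2, $\mathcal N_j\le n$.

This completes the induction. The lemma follows from \eqref{eq:gaps}, with $m=2n+1$.
\end{proof}

\begin{theorem}\label{thm:endpoints}
Almost surely, $\gamma^{a_k}(t_k)\to\gamma^{a_0}(t)$ whenever $t_k\to t$ in $[0,T]$ and either $a_k\searrow a_0=1/2$ or $a_k\nearrow a_0=3/16$.
\end{theorem}

\begin{proof}
Write $\gamma=\gamma^{a_0}$. We use two facts about fixed parameters. First, every $z\in\barH$ with finite lifetime $\zeta$ equals $\gamma(\zeta)$, where $0$ has lifetime $0$. This holds because the hull at time $t$ is $\gamma[0,t]$ for $\kappa=4$ and for $\kappa>8$ \cite[Sections 6 and 7]{RS05}. Second, for $a_0\le1/4$, two distinct positive solutions never die at the same time. This is \cite[Proposition 1.21]{Law05}, applied at all rational starting times.

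Choose $y_k\to0$ such that $z_k=\hat f^{a_k}_{t_k}(\ii y_k)$ is within $1/k$ of $\gamma^{a_k}(t_k)$. Let $Z^k=Z^{a_k}(z_k)$. By \eqref{eq:apriori} we may assume that $z_k\to z\in\barH$, and we have to show $z=\gamma(t)$. Let $\zeta$ be the lifetime of $z$ for the parameter $a_0$, so that $z=\gamma(\zeta)$. Solutions depend continuously on their data before their lifetime, and $Z^k_{t_k}\to0$. Hence $\zeta\le t$, and there are times $r_k\le t_k$ with $r_k\to\zeta$ and $Z^k_{r_k}\to0$.

If $a_0=1/2$, Lemma~\ref{le:four} gives $\zeta=t$, and we are done.

Let $a_0=3/16$ and $\zeta<t$. By Lemma~\ref{le:excursions}, $[r_k,t_k]$ is covered, up to measure $o(1)$, by at most $m$ intervals on which $|X^k|\ge Y^k$ and at whose endpoints $Z^k=o(1)$. Along a subsequence, these converge to finitely many intervals covering $[\zeta,t]$. It suffices to show $\gamma(p)=\gamma(q)$ for each non-trivial limit interval $[p,q]$. By symmetry, assume that $X^k>0$ on the approximating intervals.

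For $x>0$, let $R^x$ be the real solution with parameter $a_0$ and $R^x_p=x$, extended slightly to the left of $p$ if $p>0$. By Lemma~\ref{le:compare}, it dominates $X^k$ for large $k$. So it is alive on $[p,q[$. The same is true for $R^{x/2}$, and hence $R^x$ is still alive at time $q$. The upper bound of Lemma~\ref{le:compare}, with $k\to\infty$ and then $y\searrow0$, gives $R^x_q\le x$. Finally $\hat f^{a_0}_p(x)=\hat f^{a_0}_q(R^x_q)$, and letting $x\searrow0$ yields $\gamma(p)=\gamma(q)$.
\end{proof}

\section{Exceptional values of $\kappa$}\label{sec:exceptional}

In this section we prove Theorem~\ref{thm:main2}. We use the following deterministic criterion.

\begin{lemma}\label{le:nocurve}
Suppose that a trajectory has finite lifetime $\zeta$, that $\Lambda_{\zeta-}<\infty$, and that $\liminf_{t\nearrow\zeta}\phi_t<\infty$. Then the chain is not generated by a curve on $[0,\zeta]$.
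\end{lemma}

\begin{proof}
Suppose that $\gamma$ generates the chain, and let $z$ be the starting point. By \eqref{eq:identities}, $\Upsilon$ is bounded below, so Koebe's theorem gives $\gamma(\zeta)\ne z$. Now $\pi^{-1}\arg Z_t$ is the probability that a planar Brownian motion from $z$ leaves $f_t(\HH)$ through the prime ends $\hat f_t(]-\infty,0[)$. Let $s<t<\zeta$. A path that leaves $f_s(\HH)$ without touching $\gamma[s,t]$ leaves $f_t(\HH)$ at the same moment. It does so on the same side, because real solutions keep their sign.

Thus $\pi^{-1}|\arg Z_t-\arg Z_s|$ is at most the probability of touching $\gamma[s,\zeta]$ before leaving $\barH$. This tends to $0$ as $s\nearrow\zeta$. Hence $e^{-\phi_t}=\sin\arg Z_t$ converges, and its limit is positive by assumption. But $Y_t\to0$, so $u_t\to\infty$. It follows that $\Lambda_{\zeta-}=\infty$, a contradiction.
\end{proof}

From now on we fix $a_*\in{]3/16,1/2[}$ with $a_*\ne1/4$, and set
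\[ \mu=|2a_*-\tfrac12|\in{]0,a_*[},\qquad\vartheta=(4a_*-1)^+\in[0,1[ . \]
We choose a small $\xi>0$, then a much smaller $\eps>0$, and let $I_*=[a_*,a_*+\eps]$. Constants implied by $O(\cdot)$ depend only on $a_*$. Constants $c,C$ may also depend on $\xi$ and $\eps$.

The next proposition says that a descent of $\psi$ provides many trials for a subsequent event. We will prove it in Section~\ref{sec:descent}.

\begin{proposition}\label{pr:descent}
Let $0<\xi<1-\vartheta$. For every sufficiently small $\eps$ there are $c>0$ and $L_0$ such that the following holds. Let $L\ge L_0$, $w,p\in{]0,1]}$, and $1\le n\le we^{(1-\xi)L}$. Let $R^1,\dots,R^n$ be real solutions with parameters $a_i\in I_*$ and starting points $x_i\in[1,2]$, both non-decreasing in $i$, such that
\[ (a_j-a_i)+(x_j-x_i)\ge w(j-i)/n\qquad\text{for }i<j . \]
Let $\sigma_i$ be the time at which the clock of $R^i$ reaches $L/\mu$, and set
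\[ \sigma_i'=\sigma_i+L^2(R^i_{\sigma_i})^2,\qquad E_i=\{|\psi^i(u)+\mu u|\le1+\eps u\text{ for all }u\le L/\mu\}. \]
If the events $F_i\in\cF_{\sigma_i'}$ satisfy $\pr(F_i\mid\cF_{\sigma_i})\ge p$ on $E_i$, then
\[ \pr\Big(\bigcup_iE_i\cap F_i\Big)\ge c\min\big\{w^{\vartheta+\xi},\ npe^{-(\vartheta+\xi)L}\big\}. \]
\end{proposition}

\subsection{The inductive construction}

We follow the trajectory started from $\ii$, and adjust its parameter in stages. There are two cases.
\begin{itemize}
\item \emph{Case I: $a_*<1/4$.} Let $M_k=2^k$ and $q_k=e^{-M_k/2}$.
\item \emph{Case II: $a_*>1/4$.} Let $M_1=2$. The numbers $M_{k+1}\ge2M_k$ and a constant $q_k=q>0$ will be chosen below.
\end{itemize}
Let $\ell_k=M_k^{-6}e^{-M_k}$. Call a pair $(a,t)$ \emph{$k$-good} if $a_*\le a\le a_*+\eps-2\ell_k$, the trajectory $Z^a(\ii)$ is alive at time $t$,
\[ u_t\le M_k^2,\qquad\max_{[0,t]}\phi\le M_k,\qquad\Lambda_t\le2-1/k,\qquad J_t=k, \]
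and $J_s=0$ for some $s\le t$ with $u_s\ge k$. The $k$-good pairs with $t$ in a compact interval form a compact set.

For a $k$-good pair we have $e^{-2}\le Q\le e^{M_k}$ on $[0,t]$. If $k$ is large and $|b-a|\le2\ell_k$, then Lemma~\ref{le:perturb} applies with $\eta=O(M_k^{-4})$ and $\beta=O(M_k^{-2})$. Since $|Z^a_t|\le e^kY^a_t$, it gives
\begin{equation}\label{eq:past}
\sup_{[0,t]}\big(|\phi^b-\phi^a|+|u^b-u^a|+|\Lambda^b-\Lambda^a|\big)=O(M_k^{-2}),\qquad|Z^b_t-Z^a_t|\le Y^a_t/2 .
\end{equation}

An \emph{extension to level $K$} of a $k$-good pair $(a,t)$ is a sequence of $j$-good pairs $(b_j,t_j)$, $k\le j\le K$, that starts with $(a,t)$ and satisfies
\[ 0\le b_{j+1}-b_j\le\ell_j,\qquad t_j\le t+k(X^a_t)^2 . \]

\begin{proposition}\label{pr:extension}
If $\xi$ and then $\eps$ are small enough, there is $k_0$ such that the following holds for $k_0\le k\le K$. Let $t$ be a stopping time and let $a$ be $\cF_t$-measurable. On the event that $(a,t)$ is $k$-good, it has an extension to level $K$ with conditional probability at least $q_k$, given $\cF_t$.
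\end{proposition}

\begin{proof}
We use downward induction on $k$; the case $k=K$ is trivial. All probabilities are conditional on $\cF_t$. Let $x=X^a_t$. For $b\in[a,a+\ell_k]$, let $R^b$ be the real solution with parameter $b$ started from $x$ at time $t$. Its clock and its process $\psi^b$ start from $0$.

\textbf{Step 1: the ascent.} Consider the condition
\begin{equation}\label{eq:tube}
|\psi^a(u)-\mu u|\le1+3\eps u .
\end{equation}
Let $u^*$ be the clock time of $R^a$ at which $R^{a+\ell_k}/R^a$ first equals $1+\eps$. If \eqref{eq:tube} holds up to a clock time $v\le2M_k/\mu$, then Lemma~\ref{le:perturb} applies to these two solutions with $\eta\le C\ell_ke^{6\eps v}\le e^{-M_k/2}$. It shows that $u^*>v$.

In Case I, let $H=2(1-\xi)M_k$, and let $A$ be the event that \eqref{eq:tube} holds up to $H/\mu$. The drift of $\psi^a$ is $-\mu+O(\eps)$. By Girsanov's theorem,
\begin{equation}\label{eq:ascentcost}
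\pr(A)\ge ce^{-(2\mu+O(\eps))H}\ge ce^{-(4\mu+O(\eps))M_k}.
\end{equation}

In Case II, let $H=\mu u^*$. Let $A$ be the event that \eqref{eq:tube} holds up to $H/\mu$ and that $H\le(1-\xi)M_{k+1}$. The drift of $\psi^a$ is now within $2\eps$ of $\mu$. So \eqref{eq:tube} holds forever with probability at least $2c_0$, where $c_0=c_0(\eps)>0$. For $u\le u^*$, equation \eqref{eq:diff} gives
\[ \eps\ge\frac{R^{a+\ell_k}-R^a}{R^a}\ge\frac{\ell_k}2\int_0^ue^{\psi^a(v)-\psi^a(u)}\,dv . \]
The variables $\int_{j-1}^je^{\psi^a(v)-\psi^a(j)}dv$, $j\ge1$, are independent. Each exceeds $2/\ell_k$ with a probability that is bounded below in terms of $\ell_k$. So we can choose a deterministic $M_{k+1}\ge2M_k$ such that $\pr(A)\ge c_0$.

In both cases, let $\tau$ be the time at which the clock of $R^a$ reaches $H/\mu$. Then $A\in\cF_\tau$, and on $A$ we have
\[ M_k\le H\le(1-\xi)M_{k+1},\qquad R^a\le R^b\le(1+\eps)R^a\quad\text{on }[t,\tau]. \]
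In particular, up to time $\tau$ all the clocks agree up to a factor $1+O(\eps)$, and $\psi^b(u)=(\mu+O(\eps))u+O(1)$.

\textbf{Step 2: the descent.} Let $L=(1-\xi)H$ and $n=\lfloor we^{(1-\xi)L}\rfloor$, where $w=\ell_k$ in Case I and $w=\eps$ in Case II. In Case I, let $a_i=a+\ell_ki/n$. In Case II, define $a_i\in[a,a+\ell_k]$ by $R^{a_i}_\tau=(1+\eps i/n)R^a_\tau$. Restart the solutions $R^{a_i}$ at time $\tau$ and apply Brownian scaling by $R^a_\tau$. Conditionally on $\cF_\tau$, they satisfy the hypotheses of Proposition~\ref{pr:descent}. Let $E_i,\sigma_i,\sigma_i'$ be as defined there, expressed in the original time scale.

We work on $A\cap E_i$, and write $\psi=\psi^{a_i}$ and $R=R^{a_i}$. On $[t,\sigma_i]$, the process $\psi$ first rises linearly to $(1+O(\eps))H$. It then falls to $(\xi+O(\eps))H$, staying above $\xi H/2$ on the way down. This takes clock time at most $2H/\mu$. Hence $\psi\ge-C$ and $\int e^{-\psi}du\le C$. Since $\mu<a_*$, we also have $R(u)=xe^{\psi(u)-a_iu}\le Cxe^{-cu}$. Therefore
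\begin{equation}\label{eq:window}
\sigma_i'\le t+Cx^2\le t+kx^2 .
\end{equation}

Now compare the trajectory $Z^{a_i}(\ii)$ with $R$, from time $t$ on. By \eqref{eq:past}, both $|Z^{a_i}_t-x|$ and $Y^{a_i}_t$ are comparable to $e^{-k}x$. Lemma~\ref{le:perturb} applies with $\eta\le Ce^{-k-\psi}$ and $\beta\le Ce^{-k}$. It shows that
\[ X^{a_i}>0\quad\text{and}\quad\phi^{a_i}=k+\psi+O(1)\qquad\text{on }[t,\sigma_i]. \]
So $\Lambda^{a_i}$ grows by at most $Ce^{-2k}$ on this interval, and $J^*:=J^{a_i}_{\sigma_i}$ lies in $[k+2,2\xi H]$.

\textbf{Step 3: a quick visit to the imaginary axis.} Consider the following piecewise linear function of clock time. It goes from $J^*$ to $k$ with slope $-1$, then to $-1$ in time $k^{-3}$, and then to $k+2$ in time $k^{-3}$. Let $t'$ be the first time at which $J^{a_i}$ equals $k+1$, after its first zero following $\sigma_i$. Let $F_i'$ be the event that $J^{a_i}$ stays within $1/2$ of our function from $\sigma_i$ until $t'$.

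By \eqref{eq:J}, the law of $J$ has density $\exp(\nu(\phi-\phi_0)-\frac{\nu^2}2u-\frac{\nu(1-\nu)}2\Lambda)$ with respect to Wiener measure. Together with the Cameron--Martin formula and $H\ge2^k$, this gives
\[ \pr(F_i'\mid\cF_{\sigma_i})\ge e^{-O(J^*+k^5)}\ge e^{-O(\xi)H}. \]

On $F_i'$ the pair $(a_i,t')$ is $(k+1)$-good. Indeed, for large $k$,
\begin{align*}
u_{t'}&\le M_k^2+O(M_{k+1})\le M_{k+1}^2,\\
\max_{[0,t']}\phi&\le\max\{M_k+1,\ k+(1+O(\eps))H+C\}\le M_{k+1},\\
\Lambda_{t'}&\le2-1/k+O(M_k^{-2})+Ce^{-2k}+2k^{-3}\le2-1/(k+1).
\end{align*}
The new zero of $J$ occurs at a clock time larger than $k+1$. The condition on the parameter holds because $2\ell_{k+1}\le\ell_k$. Moreover, $|Z^{a_i}|\le CR_{\sigma_i}$ on $[\sigma_i,t']$, so
\[ t'+(k+1)(X^{a_i}_{t'})^2\le\sigma_i+C(H+k)R_{\sigma_i}^2\le\sigma_i' . \]

Let $F_i$ be the event that $E_i\cap F_i'$ occurs and that $(a_i,t')$ has an extension to level $K$. By the last display, $F_i\in\cF_{\sigma_i'}$. By \eqref{eq:window}, on $A\cap F_i$ the pair $(a,t)$ has an extension to level $K$. By the induction hypothesis, Proposition~\ref{pr:descent} applies with $p=e^{-O(\xi)H}q_{k+1}$.

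\textbf{Step 4: the exponents.} In Case I we have $\vartheta=0$, $n\ge e^{(1-O(\xi))M_k}$, and $q_{k+1}=e^{-M_k}$. Both terms of the minimum in Proposition~\ref{pr:descent} are thus at least $e^{-O(\xi)M_k}$. By \eqref{eq:ascentcost}, an extension exists with probability at least
\[ c\,e^{-(4\mu+O(\xi))M_k}. \]
The condition $a_*>3/16$ says exactly that $4\mu<1/2$. So this is at least $q_k$ for small $\xi$ and large $k$.

In Case II, let $q=c_0c\,\eps$, with $c$ from Proposition~\ref{pr:descent}. The condition $a_*<1/2$ says exactly that $\vartheta<1$. For small $\xi$ and large $k$ we get
\[ npe^{-(\vartheta+\xi)L}\ge\tfrac12\eps q\,e^{(1-\vartheta-O(\xi))H}\ge1 . \]
So the minimum is at least $\eps$, and an extension exists with probability at least $q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main2} and Corollary~\ref{cor:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
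Let $t$ be the first time at which $(a_*,t)$ is $k_0$-good. It is finite with positive probability. Indeed, it suffices that $J$ moves quickly to $k_0$, stays near $k_0$ for clock time $k_0$, and then moves quickly to $0$ and back. When $t$ is finite, the bounds on $u$ and $\phi$ show that $t+k_0(X^{a_*}_t)^2\le T_0$ for a deterministic $T_0$.

By Proposition~\ref{pr:extension}, there is an event $\mathcal E\in\cF_{T_0}$ of positive probability on which $(a_*,t)$ has extensions to all levels. By compactness and a diagonal argument, it then has an infinite extension $(b_j,t_j)_{j\ge k_0}$. Let $a=\lim b_j\in I_*$, so that $|a-b_j|\le2\ell_j$. By \eqref{eq:past}, for each large $j$ there is a time before $T_0$ at which $Z^a(\ii)$ is alive and
\[ u\ge j-1,\qquad\phi\le1,\qquad\Lambda\le3 . \]
So the lifetime is at most $T_0$, and these times converge to it. By Lemma~\ref{le:nocurve}, the chain with parameter $a$ is not generated by a curve on $[0,T_0]$.

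Let $\mathcal E_m$ be the event $\mathcal E$ for the Brownian motion $(mB_{s/m^2})_{s\ge0}$. The event $\limsup_m\mathcal E_m$ has probability at least $\pr(\mathcal E)$ and belongs to $\cF_{0+}$. By Blumenthal's law it has probability one. Thus, almost surely, for every $T>0$ some $a\in[a_*,a_*+\eps]$ has no trace on $[0,T]$. It remains to let $a_*$ run through a countable dense set, and $\eps$ through a sequence tending to $0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:main}, (iii) implies (i) and (ii). By Theorem~\ref{thm:main2}, (i) implies (iii). Finally, a continuous modification agrees with the trace for all rational $\kappa\in I$. By the Carath\'eodory kernel theorem it then generates the chain on $[0,1]$ for every $\kappa\in I$, as in Part~3 of the proof of \cite[Theorem 3.2]{FTY21}. So (ii) implies (iii), again by Theorem~\ref{thm:main2}.
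\end{proof}

\section{Proof of Proposition~\ref{pr:descent}}\label{sec:descent}

We use the second moment method with Girsanov weights. The main point is that the trials take place one after another. Write $U=L/\mu$.

\subsection{Separation of two solutions}

Fix $i<j$. Let $\delta=w(j-i)/n\in[e^{-(1-\xi)L},1]$ and
\[ v=(1+\xi/2)\mu^{-1}\log(1/\delta)+C_1, \]
where $C_1\ge1$ is a constant. Then $v\le(1-\xi/2)U+C_1$, so $v+1<U$ for large $L$. Let $\tau$ be the time at which the clock of $R^j$ reaches $v+1$.

\begin{lemma}\label{le:separation}
If $\eps$ is small, and $C_1$ and then $L_0$ are large, then $\sigma_i'\le\tau$ on $E_i\cap E_j$.
\end{lemma}

\begin{proof}
Let $\lambda=\mu+a_*$. On $E_i\cap E_j$, each of the two solutions satisfies, in its own clock,
\begin{equation}\label{eq:decay}
R(u)=\exp\big(-(\lambda+O(\eps))u+O(1)\big),\qquad u\le U .
\end{equation}
Suppose that $\sigma_i'>\tau$. Let $s$ be the time at which the clock of $R^j$ reaches $v$. Let $u$ be the clock time of $R^i$ at time $s\wedge\sigma_i$. Since $dt=R^2\,du$ and $L^2\le Ce^{\eps U}$, \eqref{eq:decay} gives
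\[ ce^{-2(\lambda+O(\eps))v}\le\tau-s<\sigma_i'-s\le Ce^{-2(\lambda-O(\eps))u}. \]
Hence $u\le(1+O(\eps))v+C<U$. In particular $s<\sigma_i$.

By \eqref{eq:diff}, the difference $\Delta=R^j-R^i\ge0$ satisfies
\[ \dot\Delta\ge\frac{a_j-a_i}{R^j}-\frac{a_i\Delta}{(R^i)^2}. \]
Moreover, $\int_0^sdr/R^j_r=\int_0^vR^j(v')\,dv'\ge c$. It follows that
\[ c\,\delta e^{-a_iu}\le\Delta_s\le R^j_s\le Ce^{-(\lambda-O(\eps))v}. \]
With the bound on $u$, this gives $\delta\le Ce^{-(\mu-O(\eps))v}$, where $C$ does not depend on $C_1$. For small $\eps$ and large $C_1$, this contradicts the definition of $v$.
\end{proof}

\subsection{The second moment}

Let $\nu_i=2a_i-\frac12$ and $h_i=-\mu-\nu_i$. The martingale
\[ G_i(u)=\exp\big(h_i(\psi^i(u)-\nu_iu)-\tfrac12h_i^2u\big)=\exp\big(h_i(\psi^i(u)+\mu u)+\tfrac12h_i^2u\big) \]
changes the drift of $\psi^i$ to $-\mu$. We have $h_i=O(\eps)$ if $a_*<1/4$, and $h_i=-2\mu+O(\eps)$ if $a_*>1/4$. In both cases $h_i^2/2=\vartheta\mu+O(\eps)$. As long as the inequality defining $E_i$ holds, we therefore have
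\begin{equation}\label{eq:weight}
G_i(u)\le Ce^{(\vartheta+O(\eps))\mu u}.
\end{equation}

Define
\[ S_i=\frac{G_i(U)\,1_{E_i\cap F_i}}{\pr(F_i\mid\cF_{\sigma_i})},\qquad S=\sum_{i=1}^nS_i . \]
Then $\ex S_i=\ex[G_i(U)1_{E_i}]$ is the probability that a standard Brownian motion stays within $\pm(1+\eps u)$ up to time $U$. So $c\le\ex S_i\le1$. By \eqref{eq:weight},
\[ \ex S_i^2\le Cp^{-1}e^{(\vartheta+\xi)L}. \]

For $i<j$, take $\delta$, $v$, and $\tau$ as above. The martingale property and \eqref{eq:weight} give
\[ \ex[S_j\mid\cF_\tau]\le Ce^{(\vartheta+O(\eps))\mu v}\le C\delta^{-\vartheta-\xi}. \]
By Lemma~\ref{le:separation}, $S_iS_j=S_i1_{\{\sigma_i'\le\tau\}}S_j$. The variable $S_i1_{\{\sigma_i'\le\tau\}}$ is $\cF_\tau$-measurable, so
\[ \ex[S_iS_j]\le C\big(w(j-i)/n\big)^{-\vartheta-\xi}. \]
Since $\vartheta+\xi<1$, summing over $i$ and $j$ yields
\[ \ex S^2\le Cn^2w^{-\vartheta-\xi}+Cnp^{-1}e^{(\vartheta+\xi)L}. \]
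The proposition now follows from $\pr(S>0)\ge(\ex S)^2/\ex S^2$ and $\ex S\ge cn$. \qed

\end{document}
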